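# Symplectic surfaces can be symplectically knotted

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct closed symplectic surfaces that are smoothly isotopic but not isotopic through symplectic surfaces. For every $g\ge 0$, there is a rational Kähler surface containing infinitely many such connected surfaces of genus $g$, with simply connected complement. A disconnected example, made of four $(-2)$-spheres, exists in $\mathbb{CP}^2\#7\overline{\mathbb{CP}}{}^2$. The invariant is the lift of a braid factorization through a fiberwise branched covering of a blown-up pencil of spheres.

## 1. Introduction

Two closed embedded symplectic surfaces in a symplectic four-manifold $(X,\omega)$ are *symplectically isotopic* if a smooth family of embedded $\omega$-symplectic surfaces joins them.

**Question.** If two symplectic surfaces are smoothly isotopic, must they be symplectically isotopic?

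### Previous results

Smooth symplectic curves of a given degree in $\mathbb{CP}^2$ are unique up to symplectic isotopy in degrees at most $2$ by Gromov [Gr], and in degrees at most $17$ by Siebert and Tian [ST].

Fintushel and Stern [FS] found infinite families of homologous, non-isotopic symplectic tori. Further families, including surfaces of higher genus, are due to Smith [Sm], Etgü and Park [EP], and Park, Poddar and Vidussi [PPV]. For singular plane curves, see Moishezon [Moi] and Auroux, Donaldson and Katzarkov [ADK]. In four-manifolds with boundary, Hayden [Ha] found symplectic surfaces that are topologically but not smoothly isotopic. In all these examples the surfaces are already smoothly non-isotopic.

For Lagrangian spheres, Seidel [Se1] showed that smooth isotopy does not imply Lagrangian isotopy. The question for symplectic surfaces is discussed in the introduction of [Vi], where Vidussi records that he knows no smoothly isotopic symplectic surfaces that are "symplectically knotted". To my knowledge, no example has been given since.

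### Results

The answer to the Question is no, in every genus.

**Theorem A.** *Let $g\ge0$ and $m\ge 9965+900g$. On $X=\mathbb{CP}^2\#m\overline{\mathbb{CP}}{}^2$ there exist*

- *a Kähler form $\omega$,*
- *a connected embedded symplectic surface $S$ of genus $g$ with simply connected complement, and*
- *a symplectomorphism $\varphi$ that is smoothly isotopic to the identity,*

*such that no two of the surfaces $\varphi^k(S)$, $k\in\mathbb Z$, are symplectically isotopic.*

In particular, one smooth isotopy class of embedded spheres can contain infinitely many symplectic isotopy classes. The bound on $m$ has not been optimized. Disconnected examples are much smaller.

**Theorem B.** *For every $m\ge7$, there exist a Kähler form on $\mathbb{CP}^2\#m\overline{\mathbb{CP}}{}^2$, a disjoint union $S$ of four symplectic spheres of square $-2$, and a symplectomorphism $\varphi$ smoothly isotopic to the identity, such that no two of the $\varphi^k(S)$ are symplectically isotopic.*

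As in Seidel's Lagrangian examples, the members of each family differ by ambient symplectomorphisms. The theorems say nothing about the isotopy problem in $\mathbb{CP}^2$ itself.

### Method and credit

The starting point is Mori's paper [Mo]. He blows up a pencil of spheres at the multiple points of a line arrangement and lifts braid factorizations through fiberwise simple branched coverings. Some factors lift to the identity, and the surviving monodromy distinguishes symplectic fillings.

We apply this idea to a multisection $S$ of a blown-up ruled surface. Under a symplectic isotopy of $S$, the branch points of its projection to the base can travel around the singular fibers. We therefore construct a three-fold covering for which every factor coming from a branch point lifts to the identity. The Hesse arrangement supplies the relation that makes this possible. The surviving monodromy is a representation of the fundamental group $\Pi$ of the base punctured at the singular fibers.

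We choose $\omega$ so that the singular fibers can never collide. Then $\Pi$ is canonically marked, and the representation is not subject to Hurwitz moves. This marking is a version of the homomorphisms from symplectic mapping class groups to sphere braid groups studied by Seidel [Se2], Evans [Ev], and Li, Li and Wu [LLW]. Smoothly, the singular fibers can pass through one another, which is why the surfaces are smoothly isotopic.

## 2. Surfaces from positive relations

Fix a set $P=\{p_1,\dots,p_d\}\subset\mathbb P^1$ with $d\ge4$, and let $\mathrm{Mod}$ be the mapping class group of $(\mathbb P^1,P)$. We use [FM] for standard facts about this group.

An *arc* is an embedded arc joining two points of $P$ and otherwise disjoint from $P$. Write $\sigma_\alpha$ for the positive half twist along an arc $\alpha$, and $\tau_c$ for the positive Dehn twist about a simple closed curve $c$. Write $\tau_\alpha$ for the Dehn twist about the boundary of a disk neighborhood of $\alpha$. Let $\alpha_1,\dots,\alpha_{d-1}$ be a standard chain of arcs, with $\alpha_i$ joining $p_i$ to $p_{i+1}$.

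A *positive relation* is a word $w=(w_1,\dots,w_\ell)$ whose letters are positive half twists or positive Dehn twists, and whose product is $1$ in $\mathrm{Mod}$. We allow twists about curves enclosing zero or one point of $P$. Although $\tau_\alpha=\sigma_\alpha^2$ in $\mathrm{Mod}$, we distinguish the single letter $\tau_\alpha$ from the two letters $\sigma_\alpha,\sigma_\alpha$. Let $I$ be the set of positions of the Dehn twist letters, and assume $n=|I|\ge1$.

### 2.1. The pair $(X,S)$

The following realization of a factorization is standard and goes back to Moishezon [Moi].

In a disk $\Delta\subset\mathbb P^1$, choose small disjoint disks $\Delta_1,\dots,\Delta_\ell$ with centers $b_j$. Join them to a base point by disjoint paths. This gives a geometric system of loops $\gamma_j$ with $\gamma_1\cdots\gamma_\ell=1$ in $\pi_1(\mathbb P^1\setminus\{b_1,\dots,b_\ell\})$. We compose loops so that monodromy is a homomorphism.

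Let $z$ be a coordinate centered at $b_j$, and let $y$ be the fiber coordinate. Place the following holomorphic curve in $\Delta_j\times\mathbb P^1$.

- If $w_j$ is a half twist, take $\{y^2=z\}$ and $d-2$ constant sections disjoint from it.
- If $w_j=\tau_c$ and $c$ encloses $e$ points, take $e$ distinct lines $\{y=a_iz\}$ and $d-e$ constant sections disjoint from them and from $\{y=0\}$.

Over the path from the base point to $\Delta_j$, choose a path of $d$-point configurations, starting at $P$, such that the monodromy along $\gamma_j$ is $w_j$. This is possible because the local monodromy has the required conjugacy class, and every mapping class is induced by a loop of configurations. Extend the family over the rest of $\Delta$ by a retraction.

The loop of configurations over $\partial\Delta$ has trivial mapping class. Since $\mathrm{Diff}^+(S^2)\simeq SO(3)$, it is homotopic to the loop obtained by rotating a fixed configuration $\epsilon$ times, for some $\epsilon\in\{0,1\}$. The family therefore extends over the complementary disk inside the Hirzebruch surface $\mathbb F_\epsilon$.

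Blow up the points $(b_j,0)$ for $j\in I$. We obtain a projective surface
$$\pi\colon X\to\mathbb P^1,\qquad X\cong\mathbb{CP}^2\#(n+1)\overline{\mathbb{CP}}{}^2 .$$
Let $F$ be the fiber class and $D$ the union of the $n$ singular fibers. Each singular fiber consists of two $(-1)$-spheres meeting at a node.

Let $S\subset X$ be the proper transform of the surface just constructed. It is smooth and embedded, and it is holomorphic over the disks $\Delta_j$. It avoids the nodes of $D$ and meets $D$ transversely. The map $\pi|_S$ is a branched covering of degree $d$, with one simple branch point for each half twist letter. We orient $S$ by this map.

Put
$$U=X\setminus D,\qquad B=\mathbb P^1\setminus\{b_j:j\in I\}.$$
Since $U\to B$ is a sphere bundle, we may identify
$$\Pi:=\pi_1(U)=\pi_1(B).$$

### 2.2. A smoothly trivial diffeomorphism

Let $\delta\subset\operatorname{int}\Delta$ be a simple closed curve disjoint from all the $\Delta_j$. It will be specified in Section 4. Let $\beta$ be the square of the Dehn twist about $\delta$, supported in a thin annulus. Define $f\colon X\to X$ to be $\beta\times\mathrm{id}$ over this annulus and the identity elsewhere. In particular, $f$ is the identity near $D$.

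**Lemma 2.1.** *The diffeomorphism $f$ is smoothly isotopic to the identity.*

*Proof.* Define a diffeomorphism $f_0$ of $\mathbb F_\epsilon$ in the same way, using a single Dehn twist. It is the identity on a union $V$ of $n$ small balls around the blow-up points. It is isotopic to the identity of $\mathbb F_\epsilon$, by rotating the disk bounded by $\delta$. Consider the exact sequence of groups
$$\pi_1\mathrm{Emb}^+(V,\mathbb F_\epsilon)\to\pi_0\mathrm{Diff}(\mathbb F_\epsilon\ \mathrm{rel}\ V)\to\pi_0\mathrm{Diff}(\mathbb F_\epsilon).$$
The embedding space is weakly equivalent to an $SO(4)^n$-bundle over the space of ordered $n$-point configurations in $\mathbb F_\epsilon$. That configuration space is simply connected, because $\mathbb F_\epsilon$ is simply connected and the diagonals have codimension four. Hence the first group is a quotient of $(\mathbb Z/2)^n$.

It follows that $f_0^2$ is isotopic to the identity relative to $V$. This isotopy lifts to the blow-up. ∎

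### 2.3. The form $\omega$ and the symplectomorphism $\varphi$

The anticanonical class is positive on every component of every fiber. Thus $c_1(X)+N_0\,\mathrm{PD}(F)$ contains a Kähler form $\kappa$ for a large integer $N_0$. Let $\Omega$ be a positive area form of total area one on the base. For a positive integer $N$, put
$$\omega=\kappa+N\pi^*\Omega,\qquad \omega_t=(1-t)\omega+tf^*\omega\quad(0\le t\le1).$$
The form $\omega$ is Kähler and integral, and **every irreducible component of $D$ has area one**. Fix $N$ large enough that the following two statements hold.

1. *The surface $S$ is $\omega$-symplectic.* Over the disks $\Delta_j$ it is holomorphic, and on the remaining compact part $\pi^*\Omega|_S$ is positive.
2. *Every $\omega_t$ is symplectic.* Away from the annulus, $\omega_t=\omega$. Over the annulus, $\omega_t=\kappa_t+N\pi^*\Omega_t$, where $\kappa_t$ is positive on the fibers and $\Omega_t$ is positive on the base. So $\omega_t^2=\kappa_t^2+2N\kappa_t\wedge\pi^*\Omega_t$ is positive for large $N$.

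The forms $\omega_t$ are cohomologous by Lemma 2.1. Moser's theorem gives an isotopy $\mu_t$ with $\mu_0=\mathrm{id}$ and $\mu_t^*\omega_t=\omega$. Then
$$\varphi=f\circ\mu_1$$
is a symplectomorphism of $(X,\omega)$ that is smoothly isotopic to the identity.

## 3. Symplectic isotopies preserve a marking of the base

Let $\mathcal J$ be the contractible space of $\omega$-compatible almost complex structures. Fix $J\in\mathcal J$ that makes $S$ holomorphic and equals the integrable structure near $D$. We use [MS] for standard facts about holomorphic curves. This section proves the following statement.

**Proposition 3.1.** *If $\varphi^k(S)$ is symplectically isotopic to $S$, then some diffeomorphism $h$ of $X$ preserves both $D$ and $S$ and induces the outer automorphism $\beta_*^k$ of $\Pi$.*

### 3.1. Persistence of the singular fibers

**Lemma 3.2.** *For every $J'\in\mathcal J$, the class of each irreducible component of $D$ has a unique embedded $J'$-holomorphic sphere. These spheres vary smoothly in smooth families of $J'$. Their union $D_{J'}$ consists of $n$ disjoint pairs, and the spheres in each pair meet transversely once.*

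*Proof.* Let $E$ be one of these classes, and join $J$ to $J'$ by a smooth path. Since $\omega$ is integral and $\omega(E)=1$, a holomorphic sphere in class $E$ cannot be multiply covered and cannot break. By adjunction it is embedded. By automatic transversality [HLS] it is regular of index zero.

The set of times at which such a sphere exists is therefore open. It is closed by Gromov compactness, and it contains the initial time. Uniqueness follows from $E^2=-1$ and positivity of intersections. Smooth dependence follows from the implicit function theorem. Finally, distinct classes in the list have intersection number $0$ or $1$, so positivity of intersections gives the stated pattern. ∎

A smooth path from $J'$ to $J''$ thus gives an isotopy from $D_{J'}$ to $D_{J''}$ through configurations with transverse double points. It extends to an ambient isotopy and yields an isomorphism
$$T_{J'\to J''}\colon\pi_1(X\setminus D_{J'})\to\pi_1(X\setminus D_{J''}).$$
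All such isomorphisms are considered up to conjugation.

Over any smooth family in $\mathcal J$, the complements form a locally trivial bundle, and $T$ is transport in this bundle. Since $\mathcal J$ is contractible, $T_{J'\to J''}$ is independent of the path.

These maps respect concatenation. If $\psi$ is a symplectomorphism acting trivially on homology, they also satisfy
$$\psi_*\,T_{J'\to J''}=T_{\psi_*J'\to\psi_*J''}\,\psi_* .\tag{1}$$
Since $D_J=D$, it follows that
$$\Theta(\psi)=T_{\psi_*J\to J}\,\psi_*\in\mathrm{Out}(\Pi)$$
defines a homomorphism on the group of such symplectomorphisms.

**Lemma 3.3.** $\Theta(\varphi)=\beta_*$.

*Proof.* Near $D$ we have $f=\mathrm{id}$ and $\omega_t=\omega$. We can therefore choose $\omega_t$-compatible structures $K_t$ that equal $J$ near $D$, with $K_0=J$ and $K_1=f^*J$.

The path $\mu_t^*K_t$ lies in $\mathcal J$ and joins $J$ to $\varphi^*J$. Its configurations are $\mu_t^{-1}(D)$. Hence $T_{J\to\varphi^*J}=(\mu_1^{-1})_*$. By (1),
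$$\Theta(\varphi)=\varphi_*\,T_{J\to\varphi^*J}=(f\mu_1\mu_1^{-1})_*=\beta_* .\qquad∎$$

### 3.2. General position

Suppose $S'$ is an embedded $J'$-holomorphic surface. Call $(S',J')$ *transverse* if $S'$ avoids the nodes of $D_{J'}$ and meets $D_{J'}$ transversely.

**Lemma 3.4.** *Let $S_t$, $0\le t\le 1$, be a symplectic isotopy, and suppose every component of $S_t$ has positive intersection number with $F$. Let $(S_0,J_0)$ and $(S_1,J_1)$ be transverse. Then there is a smooth path $J_t$ from $J_0$ to $J_1$ in $\mathcal J$ such that $S_t$ is $J_t$-holomorphic and $(S_t,J_t)$ is transverse for every $t$.*

*Proof.* The compatible linear complex structures preserving a given symplectic plane form a contractible space. So we can choose a path $J_t$, with the given endpoints, that makes $S_t$ holomorphic. We perturb it in a finite-dimensional family
$$J_{t,\lambda}=J_t\exp\Big(\sum_{i=1}^M\lambda_iY_{i,t}\Big),\qquad\lambda\in\mathbb R^M.$$
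Here each $Y_{i,t}$ is a symmetric, $J_t$-antilinear endomorphism of $TX$ that vanishes near $S_t$ and for $t$ near $0$ and $1$. Thus $S_t$ remains holomorphic. We show that, for suitable $Y_{i,t}$, transversality fails only in codimension two.

*Step 1: the available variations.* Fix $t\in(0,1)$, a sphere $C$ of $D_{J_t}$, and a point $p\in C\cap S_t$. Since $C\cdot F=0$, the sphere $C$ is not a component of $S_t$. Choose a small open disk $O\subset C$ whose closure avoids $S_t$ and the other spheres.

Let $\nu$ be the normal bundle of $C$, which has degree $-1$. The normal Cauchy–Riemann operator
$$L=\bar\partial+A\colon\Gamma(\nu)\to\Omega^{0,1}(C,\nu)$$
is an isomorphism, where $A$ is a real-linear term of order zero. A variation $\dot J$ moves $C$, to first order, by the section $\xi$ for which $L\xi$ is a fixed nonzero multiple of the normal component of $\dot J\circ J_t|_{TC}$.

This component can be any form compactly supported in $O$. Indeed, an antilinear map $TC\to\nu$ becomes a symmetric antilinear endomorphism when its adjoint is added. Hence every $\xi$ with $L\xi$ compactly supported in $O$ is produced by an allowed variation that does not move the other spheres.

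We claim that among these sections

- (a) the value $\xi(p)$ can be prescribed arbitrarily;
- (b) subject to $\xi(p)=0$, the derivative $d\xi(p)$ can be any element of $\mathrm{Hom}_{\mathbb C}(T_pC,\nu_p)$.

Choose $q\in O$, and cut off $A$ inside $O$ so that it vanishes near $q$. The modified operator acts on the bundle $\nu(2q)$ of sections with a pole of order at most two at $q$. This bundle has degree one, so the operator has real index four, and its kernel $K$ has dimension at least four.

By the similarity principle, a nonzero element of $K$ has exactly one zero as a section of $\nu(2q)$, and this zero is simple. Its derivative there is complex linear. So the kernel of evaluation $K\to\nu_p$ injects into $\mathrm{Hom}_{\mathbb C}(T_pC,\nu_p)$. Both targets have real dimension two, so both maps are onto. Multiplying elements of $K$ by a cutoff that vanishes near $q$ and equals one outside a compact subset of $O$ proves (a) and (b).

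*Step 2: nodes.* Suppose a node of $D_{J_t}$ lies on $S_t$. Apply (a) to both spheres through the node. After we include these variations among the parameters, the position of the node depends submersively on $\lambda$. The condition that it lie on $S_t$ then defines, locally, a submanifold of dimension $M-1$ in $(t,\lambda)$-space.

*Step 3: tangencies.* Suppose $C$ is not transverse to $S_t$ at $p$. Both tangent planes are complex lines, so they coincide. Include the variations in (a) and (b) among the parameters, and write $C_{t,\lambda}$ for the deformed sphere.

The triples $(t,\lambda,x)$ with $x\in C_{t,\lambda}$ form a manifold of dimension $M+3$. By (a), the condition $x\in S_t$ cuts out transversely, near the given point, a submanifold $Z$ of dimension $M+1$. Along $Z$ the projection
$$T_xC_{t,\lambda}\to T_xX/T_xS_t$$
is complex linear. It is thus a section of a complex line bundle over $Z$, and its zeros are the tangencies. A variation as in (b) is tangent to $Z$, and the derivative of the section in this direction is $d\xi(p)$. So the section is transverse to zero, and the tangencies locally form a manifold of dimension $M-1$.

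*Step 4: conclusion.* For $\lambda=0$, the bad points $(t,p)$ of each kind form a compact subset of $(0,1)\times X$. The surjectivity conditions in Steps 2 and 3 are open, and they persist when parameters are added. Hence finitely many parameters make these conditions hold at every bad point with $\lambda$ small.

The small $\lambda$ for which some time $t$ is bad therefore lie in the images of manifolds of dimension $M-1$. These images have measure zero in $\mathbb R^M$. Any other small $\lambda$ gives the required path. ∎

*Proof of Proposition 3.1.* Let $S_t$ be a symplectic isotopy from $\varphi^k(S)$ to $S$. Apply Lemma 3.4 with $J_0=\varphi^k_*J$ and $J_1=J$. Then $S_t\cup D_{J_t}$ is a smooth family of configurations with only transverse double points. So there is an ambient isotopy $\Psi_t$ with $\Psi_t(S_0)=S_t$ and $\Psi_t(D_{J_0})=D_{J_t}$.

The diffeomorphism $h=\Psi_1\varphi^k$ preserves $S$ and $D$. By definition it induces $\Theta(\varphi^k)$ on $\Pi$, and this equals $\beta_*^k$ by Lemma 3.3. ∎

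## 4. The lifted monodromy

### 4.1. A finite set of characters

Fix $r\in\{2,3\}$. Consider connected $r$-fold coverings $p\colon\widetilde U\to U$ that are simply branched along $S\cap U$. This means that meridians have monodromy a transposition in the symmetric group $\mathfrak S_r$. There are finitely many such coverings up to isomorphism, because $\pi_1(U\setminus S)$ is finitely generated.

Suppose $p_*\colon\pi_1(\widetilde U)\to\Pi$ is onto and has finitely generated kernel $K_p$. Conjugation then gives a representation of $\Pi$ on $H_1(K_p;\mathbb Q)$. Let $\chi_p$ be its character, and let $\mathcal X_r$ be the finite set of all characters obtained in this way.

If $h$ is a diffeomorphism of $X$ preserving $D$ and $S$, then $h\circ p$ is another such covering, with character $\chi_p\circ h_*^{-1}$. Proposition 3.1 therefore gives the following.

**Corollary 4.1.** *If $\varphi^k(S)$ is symplectically isotopic to $S$, then precomposition with $\beta_*^k$ permutes the finite set $\mathcal X_r$.*

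### 4.2. Computing a character

Let $\rho\colon\pi_1(\mathbb P^1\setminus P)\to\mathfrak S_r$ be a surjection sending meridians to transpositions. Let $\Sigma\to\mathbb P^1$ be the associated branched covering. A mapping class is *liftable* if it preserves $\rho$ up to conjugation. For $r=3$ its lift to $\Sigma$ is unique. For $r=2$ there are two lifts, whose actions on $H_1(\Sigma)$ differ by sign.

Call an arc $\alpha$ *matching* if the restriction of $\rho$ to a disk neighborhood of $\alpha$ has image of order two. The preimage of a matching arc contains a unique circle $\tilde\alpha$, and $\sigma_\alpha$ lifts to the Dehn twist about $\tilde\alpha$.

Call a matching arc *collapsing* if $\tilde\alpha$ bounds a disk in $\Sigma$. The half twist along a collapsing arc lifts to the identity.

Call a positive relation $w$ *admissible* if all its letters are liftable and one of the following holds:

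- $r=3$, and every half twist letter is along a collapsing arc;
- $r=2$, and there are no half twist letters.

**Lemma 4.2.** *If $w$ is admissible, then $\mathcal X_r$ contains the character of a representation $\Pi\to GL(H_1(\Sigma;\mathbb Q))$ that sends each $\gamma_j$ to the action of a lift of $w_j$.*

*Proof.* Over $B^\circ=\mathbb P^1\setminus\{b_1,\dots,b_\ell\}$, the pair $(X,S)$ is a bundle with fiber $(\mathbb P^1,P)$. The fundamental group of the complement of $S$ in this bundle is a semidirect product of $\pi_1(\mathbb P^1\setminus P)$ and the free group $\pi_1(B^\circ)$.

Each free generator changes $\rho$ by conjugation by an element of $\mathfrak S_r$. Sending the generator to that element extends $\rho$ to the semidirect product. The resulting branched covering is a $\Sigma$-bundle over $B^\circ$, and its monodromy along $\gamma_j$ is a lift of $w_j$.

Suppose $w_j=\sigma_\alpha$, so that $r=3$. By the Zariski–van Kampen presentation, $\pi_1((\Delta_j\times\mathbb P^1)\setminus S)$ is the fiber group with the two meridians along $\alpha$ identified. Since $\alpha$ is matching, $\rho$ extends over $\Delta_j$. Over the punctured disk, this extension agrees with the previous one: the two agree on the normal fiber subgroup, whose image $\mathfrak S_3$ has trivial centralizer. Gluing gives a covering $p\colon\widetilde U\to U$.

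Near the point $z=y=0$ of the model $\{y^2=z\}$, this covering consists of one unbranched sheet and the double cover $v^2=y^2-z$. The projection to the base is $z=y^2-v^2$. Hence $\widetilde U\to B$ is a Lefschetz fibration, with vanishing cycle $\tilde\alpha$ for each half twist letter $\sigma_\alpha$.

It follows that $\widetilde U$ is homotopy equivalent to a $\Sigma$-bundle over a wedge of $n-1$ circles, with $2$-cells attached along the vanishing cycles. These cycles are null-homotopic in $\Sigma$, so the cells do not change the fundamental group. We obtain an exact sequence
$$1\to\pi_1(\Sigma)\to\pi_1(\widetilde U)\to\Pi\to1 .$$
The conjugation action on $H_1(\Sigma)$ is the monodromy action. ∎

### 4.3. A criterion

**Proposition 4.3.** *Let $w$ be admissible, and suppose that $\alpha_1$ and $\alpha_2$ are matching. Suppose there are positions $i<s<j$ with*
$$w_1\cdots w_{s-1}=1,\qquad w_s=\tau_{\alpha_1},\qquad w_i=w_j=\tau_{\alpha_2}.$$
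*Take $\delta$ to be the standard curve surrounding $b_1,\dots,b_s$, so that it represents $\gamma_1\cdots\gamma_s$. Then no two of the surfaces $\varphi^k(S)$ are symplectically isotopic.*

*Proof.* The circles $\tilde\alpha_1$ and $\tilde\alpha_2$ meet once transversely. Let $a,b\in H_1(\Sigma)$ be their classes, so $a\cdot b=\pm1$. For $c\in H_1(\Sigma)$, write $t_c=1+N_c$ for the associated transvection, where $N_c(x)=(x\cdot c)c$. Then $N_c^2=0$, $\operatorname{tr}N_c=0$, and $\operatorname{tr}(N_cN_{c'})=-(c\cdot c')^2$.

Let $\chi$ be the character from Lemma 4.2. Its representation sends $\delta$ to $\pm t_a^2$, and each of $\gamma_i,\gamma_j$ to $\pm t_b^2$.

The automorphism $\beta_*^k$ conjugates $\gamma_i$ by $\delta^{\pm2k}$ and fixes $\gamma_j$. So $\beta_*^k(\gamma_i\gamma_j)$ acts as $\pm t_{b'}^2t_b^2$, where $b'=t_a^{\pm4k}(b)=b\pm4ka$. Therefore
$$\chi\big(\beta_*^k(\gamma_i\gamma_j)\big)=\pm\operatorname{tr}\big((1+2N_{b'})(1+2N_b)\big)=\pm\big(b_1(\Sigma)-64k^2\big),\tag{2}$$
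where $b_1(\Sigma)$ is the first Betti number.

Suppose two of the surfaces were symplectically isotopic. Applying a power of $\varphi$, we find $k\ne0$ such that $\varphi^k(S)$ is symplectically isotopic to $S$. By Corollary 4.1, all the characters $\chi\circ\beta_*^{kl}$, $l\in\mathbb Z$, lie in the finite set $\mathcal X_r$. But by (2), their values on $\gamma_i\gamma_j$ are unbounded. This is a contradiction. ∎

## 5. Proof of Theorem B

Take $d=4$ and $r=2$. Every mapping class is liftable and every arc is matching. The lantern relation on the sphere with four marked points reads
$$\tau_{\alpha_1}\tau_{\alpha_2}\tau_c=1,$$
where the three twisting curves realize the three partitions of $P$ into two pairs. Take
$$w=(\tau_{\alpha_1},\tau_{\alpha_2},\tau_c,\tau_{\alpha_1},\tau_{\alpha_2},\tau_c),$$
followed by $m-7$ twists about curves enclosing no point. Then $X\cong\mathbb{CP}^2\#m\overline{\mathbb{CP}}{}^2$, and Proposition 4.3 applies with $(i,s,j)=(2,4,5)$.

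The surface $S$ consists of four disjoint sections $S_1,\dots,S_4$. It remains to compute their squares. Any class $A$ with $A\cdot F=0$ is a combination of $F$ and the exceptional classes $E_j$, so $A^2=-\sum_j(A\cdot E_j)^2$. Any two points of $P$ are separated by exactly four of the twisting curves in $w$. Taking $A=[S_u]-[S_v]$ gives $S_u^2+S_v^2=-4$ for all $u\ne v$. Hence each section has square $-2$. ∎

## 6. Proof of Theorem A

To make $S$ connected, we need an admissible relation with enough half twist letters. Take $d=12$ and $r=3$. Define $\rho$ on the standard meridians by
$$\big(\underbrace{(12),\dots,(12)}_{10},\,(23),\,(23)\big).\tag{3}$$

Let $Q$ be a disk neighborhood of $\alpha_1\cup\dots\cup\alpha_9$. It contains the first ten points, and its complement is a disk neighborhood of $\alpha_{11}$.

The arc $\alpha_{11}$ is collapsing. Indeed, over the complement of $Q$, sheets $2$ and $3$ form an annulus with core $\tilde\alpha_{11}$. One boundary circle of this annulus bounds the disk formed by sheet $3$ over $Q$.

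Call a matching arc *ordinary* if the representation remains surjective on the complement of a disk neighborhood of the arc. For example, $\alpha_1$ and $\alpha_2$ are ordinary.

### 6.1. The Hesse relation

We use the classical theorem of Lüroth and Clebsch [Cl]; see also [Kl]. It states that the braid group acts transitively, by Hurwitz moves, on tuples of transpositions of a given length that generate $\mathfrak S_r$ and have product $1$.

**Lemma 6.1.** *If $\alpha$ is ordinary, then $\tau_\alpha^{-1}$ is a product of $20$ liftable positive Dehn twists.*

*Proof.* *Step 1: one example suffices.* Let $\rho'\colon\pi_1(\mathbb P^1\setminus P)\to\mathfrak S_3$ be any surjection sending meridians to transpositions, and let $\alpha'$ be ordinary for $\rho'$. Choose a geometric system of meridians whose first two members are the meridians along $\alpha'$. After conjugation, both map to $(12)$.

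The other ten images have product $1$ and generate $\mathfrak S_3$. By the Lüroth–Clebsch theorem, a braid supported away from $\alpha'$ changes them into the last ten entries of (3). Thus an orientation-preserving homeomorphism carries $(\rho',\alpha')$ to $(\rho,\alpha_1)$, up to conjugation in $\mathfrak S_3$. All such pairs are therefore equivalent, and it suffices to prove the assertion for one of them.

*Step 2: the example.* The Hesse pencil is spanned by the cubics $x^3+y^3+z^3$ and $xyz$; see [AD]. Its four singular members are triangles. Their union $H$ consists of twelve lines and has $21$ singular points. These are nine quadruple points at the base points of the pencil and twelve double points at the vertices of the triangles.

The pencil defines a map
$$\Phi\colon\mathbb P^2\setminus H\to\mathbb P^1\setminus\{\text{four points}\}.$$
Let $C\to\mathbb P^1$ be the connected triple covering with monodromies $(12),(12),(23),(23)$ at these four points. Pull its monodromy back by $\Phi$. Since the triangles are reduced, we get a homomorphism $\pi_1(\mathbb P^2\setminus H)\to\mathfrak S_3$ sending meridians to transpositions.

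Choose a point outside $H$ that lies on no line through two singular points of $H$. Blow it up and project from it. The twelve lines become sections of a sphere bundle over $\mathbb P^1$. Their braid monodromy is a positive relation in $\mathrm{Mod}$ with $21$ Dehn twists, one for each singular point of $H$.

Let $\rho'$ be the restriction of our homomorphism to a general fiber. Since $\rho'$ extends over the total space of the complement, all $21$ twists preserve it up to conjugation.

Let $v$ be a double point of $H$. Its twist has the form $\tau_{\alpha'}$. The two local meridians at $v$ commute, and commuting transpositions in $\mathfrak S_3$ are equal. So $\alpha'$ is matching.

Let $L$ be the fiber through $v$. The part of a nearby fiber outside a disk around $\alpha'$ is isotopic, in the complement of $H$, to the part of $L$ outside a disk around $v$. To see that $\rho'$ is onto and $\alpha'$ is ordinary, it therefore suffices to show that $\pi_1(L\setminus H)\to\mathfrak S_3$ is onto.

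Suppose it is not. Its image contains a transposition, so it has order two and fixes a letter. Then $\Phi|_L$ lifts to a holomorphic map $L\to C$. The line $L$ contains no base point, so $\Phi|_L$ has degree three, and the lift is an isomorphism. Hence $\Phi|_L$ is branched over all four points. But $L$ meets each of the three triangles not containing $v$ in three distinct points. This is a contradiction.

So $\alpha'$ is ordinary. Cyclically permuting the relation to put $\tau_{\alpha'}$ first expresses $\tau_{\alpha'}^{-1}$ as the product of the other $20$ twists. ∎

### 6.2. A relation containing half twists

**Lemma 6.2.** *There is an admissible relation $W$ consisting of two letters $\sigma_{\alpha_{11}}$ followed by $900$ Dehn twists.*

*Proof.* On the sphere, $\sigma_{\alpha_{11}}^2=\tau_{\partial Q}$ is the full twist on the first ten points. This full twist is the product, in a suitable order, of the $\binom{10}{2}=45$ standard pure braid generators. Each generator has the form $\tau_\alpha$ for an arc $\alpha\subset Q$.

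Each such arc is matching, because $\rho$ has image $\langle(12)\rangle$ on $Q$. It is also ordinary. With a base point on $\partial Q$, another marked point in $Q$ supplies $(12)$, and a marked point outside $Q$ supplies $(23)$.

By Lemma 6.1, $\sigma_{\alpha_{11}}^{-2}$ is therefore a product of $45\cdot20=900$ liftable positive Dehn twists. ∎

### 6.3. The surface

The half twists $\sigma_{\alpha_i}$ with $i\neq10$ are liftable. So is $\sigma_{\alpha_{10}}^3$, because $(12)$ and $(23)$ satisfy the braid relation. These elements induce all adjacent transpositions of $P$. Hence every permutation of $P$ is induced by a liftable mapping class.

For $1\le i\le11$, choose a liftable class sending $\{p_{11},p_{12}\}$ to $\{p_i,p_{i+1}\}$, and conjugate $W$ by it. Liftable classes send collapsing arcs to collapsing arcs. We obtain an admissible relation $W_i$ whose two half twists exchange $p_i$ and $p_{i+1}$.

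By Lemma 6.1, there are also relations $R_1$ and $R_2$, each consisting of $21$ liftable Dehn twists, that begin with $\tau_{\alpha_1}$ and $\tau_{\alpha_2}$ respectively.

Finally, let $c$ be a curve enclosing exactly one marked point. The twist $\tau_c$ is trivial in $\mathrm{Mod}$, so it is liftable. Put $e=m-9964-900g\ge1$ and form the concatenation
$$w=R_2\;R_1\;R_2\;W_1\cdots W_{11}\;\underbrace{W\cdots W}_{g}\;\underbrace{\tau_c\cdots\tau_c}_{e}.$$
This is an admissible positive relation. Let $(X,S)$ be the associated pair.

*The ambient manifold.* The number of Dehn twist letters is
$$n=63+900(11+g)+e=m-1.$$
So $X\cong\mathbb{CP}^2\#m\overline{\mathbb{CP}}{}^2$.

*The genus.* The half twists in $W_1,\dots,W_{11}$ generate a group acting transitively on $P$, so $S$ is connected. The map $S\to\mathbb P^1$ has degree $12$ and $2(11+g)$ simple branch points. The Euler characteristic of $S$ is therefore $24-2(11+g)=2-2g$, and $S$ has genus $g$.

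*The complement.* Since $X$ is simply connected and $S$ is connected, $\pi_1(X\setminus S)$ is normally generated by one meridian. The exceptional sphere of a letter $\tau_c$ meets $S$ transversely in one point, so this meridian is trivial. Thus $X\setminus S$ is simply connected.

*Non-isotopy.* Proposition 4.3 applies with $(i,s,j)=(1,22,43)$. With $\omega$ and $\varphi$ as in Section 2.3, no two of the surfaces $\varphi^k(S)$ are symplectically isotopic. They are all smoothly isotopic, because $\varphi$ is smoothly isotopic to the identity. This proves Theorem A. ∎
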